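\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\allowdisplaybreaks

\begin{document}

\title[Anisotropic harmonic map flows]{Small-energy regularity and global weak
solutions for anisotropic harmonic map flows in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of an elliptic quadratic energy for maps from an
$n$-dimensional domain into a closed manifold, together with its
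Ginzburg-Landau approximation. Struwe's monotonicity formula is not available
for these flows. We prove that the Chen-Struwe theory nevertheless holds in
every dimension if the ellipticity ratio is close to one, the closeness
depending only on the dimensions: (i) small energy at one scale implies
regularity, uniformly in the penalization parameter; (ii) limits of solutions
with bounded energy are weak solutions, smooth off a closed set of parabolic
codimension two; (iii) every initial map of finite energy on the torus has a
global solution of this kind. We also prove that (i) and (ii) are false for
general elliptic energies as soon as $n\ge4$.
\end{abstract}

\maketitle

\section{Introduction}

To leading order, the elastic energy of an ordered medium is a quadratic form in
the gradient of a map into a manifold. Let $n\ge3$ and let $N$ be a smooth closed
submanifold of $\R^L$. For a map $u$ from a region $\Omega\subset\R^n$ into $N$,
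put
\[
E(u)=\int_\Omega W(u,\nabla u)\,dx,\qquad W(u,p)=\tfrac12A(u)p\cdot p .
\]
Here $A(u)$ is a symmetric positive definite operator on $\R^{L\times n}$ which
depends smoothly on $u\in\R^L$, with bounded first derivatives. The Dirichlet
energy corresponds to $A=I$. The Oseen-Frank energy is of this type up to a null
Lagrangian, and so is the energy with density
$\frac12|\nabla u|^2+k(\dv u)^2$, $k>0$, for unit vector fields in $\R^n$. We write
\[
\cE u=\pa_\beta\big(W_{p_\beta}(u,\nabla u)\big)-W_u(u,\nabla u),
\]
summing over repeated indices. If $\Pi(u)$ is the orthogonal projection onto
$T_uN$, the critical points of $E$ solve $\Pi(u)\cE u=0$.

The partial regularity of minimizers of such energies goes back to
Giaquinta-Giusti \cite{GG} and Hardt-Kinderlehrer-Lin \cite{HKL}. See
\cite{DFWW} for recent progress at the boundary. These works rely on comparison
maps, which are not available for general critical points or for flows.

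The gradient flow of $E$ is
\begin{equation}\label{flow}
\pa_tu=\Pi(u)\cE u,\qquad u(x,t)\in N,
\end{equation}
and its Ginzburg-Landau approximation is
\begin{equation}\label{GL}
\pa_tu=\cE u-\ep^{-2}DF(u),\qquad u(x,t)\in\R^L,
\end{equation}
where the potential $F$ vanishes exactly on $N$. For $A=I$, Chen and Struwe
\cite{CS} proved a small-energy estimate for \eqref{GL} which is uniform in $\ep$.
They deduced the existence of global, partially regular solutions of
\eqref{flow} in all dimensions. Their proof rests on the monotonicity formula of
Struwe \cite{St} and on a pointwise Bochner inequality, and both are lost for
anisotropic energies.

For the Oseen-Frank energy, Hong and Xin \cite{HX} constructed global weak flows
in two dimensions, where the energy is scale invariant. In $\R^3$, Hong, Li and
Xin \cite{HLX} proved that the approximation converges as long as a strong
solution exists; see also \cite{FHM}. Contreras and Lamy \cite{CL} obtained
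uniform small-energy H\"older estimates for \emph{minimizers} of anisotropic
Ginzburg-Landau energies, and stressed the obstacle posed by the missing
monotonicity formula. The same obstacle for anisotropic varifolds is the subject
of \cite{DP,FT,DFT}. This leaves the question whether the Chen-Struwe theory holds
for anisotropic energies in higher dimensions. For $n\ge4$ we know of no earlier
answer, even for energies arbitrarily close to the Dirichlet energy.

In this paper we show that the answer is positive under a condition of Cordes
type on the ellipticity ratio, and negative without such a condition. We first
fix the terminology. Let $d$ be the distance to $N$.

\begin{defn}
A potential $F\in C^\infty(\R^L)$ is admissible if it is positive off $N$,
constant outside a compact set, equal to $d^2/2$ near $N$, and satisfies
$|DF|^2\le2F$. For $\ep>0$, an $\ep$-solution is a smooth solution of \eqref{GL},
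and its energy density is $e=W(u,\nabla u)+\ep^{-2}F(u)$. A $0$-solution is a
smooth solution of \eqref{flow}, and then $e=W(u,\nabla u)$.
\end{defn}

For instance, $F=\beta(d)^2/2$ is admissible if $\beta$ is smooth, $\beta(s)=s$
near $0$, $0\le\beta'\le1$, and $\beta$ is constant beyond a small value of $s$.
All potentials below are admissible.

\begin{defn}
Let $\mathcal U\subset\R^{n+1}$ be open. A map $u\in H^1_{loc}(\mathcal U;N)$ is a
weak solution of \eqref{flow} if
\begin{equation}\label{weak}
\iint\big(\pa_tu\cdot Y+W_p\cdot\nabla Y+W_u\cdot Y\big)\,dxdt=0
\end{equation}
for all compactly supported $Y\in H^1\cap L^\infty$ with $Y\in T_uN$ a.e.
\end{defn}

The last two terms in \eqref{weak} form the first variation of the energy.
Hence the notion depends only on the metric of $N$ and on the values of $W$ on
maps into $N$.

For $z=(x,t)$ we set
\[
Q_r(z)=B_r(x)\times(t-r^2,t+r^2),\qquad \Theta(z,r)=r^{-n}\int_{Q_r(z)}e\,dxdt,
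\]
and $Q_r=Q_r(0)$. The Hausdorff measure of dimension $n$ built on these cylinders
is denoted by $\mathcal P^n$. We fix $q_0=n+3$ and $\T^n=(\R/2\pi\mathbb Z)^n$.
Our hypothesis, in the operator norm, is
\begin{equation}\label{cordes}
|A(u)-I|\le\delta\qquad\text{for all }u\in\R^L .
\end{equation}
The derivatives of $A$ need not be small.

\begin{theorem}\label{thm1}
There are positive constants $\delta$ and $C$, depending only on $n$ and $L$, with
the following property. If \eqref{cordes} holds, then there is
$\eta=\eta(n,N,F,A)>0$ such that, for every $\ep\ge0$, every $\ep$-solution defined
near $\overline{Q}_r(z)$ with $\Theta(z,r)\le\eta$ satisfies
\[
r^{2-\frac{n+2}{q_0}}\|e\|_{L^{q_0}(Q_{r/4}(z))}
+r^{2-n}\int_{Q_{r/4}(z)}\big(|\nabla^2u|^2+|\pa_tu|^2\big)\,dxdt\le C\,\Theta(z,r).
\]
\end{theorem}

The proof has two parts. The first is a criterion like that of Hong, Li and Xin
\cite{HLX} for systems with no maximum principle. There one splits the equation into
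its parts tangent and normal to $N$. The tangential part does not contain $\ep$,
and the constraint lowers the order of the terms produced by the normal part. As
a result, a Serrin type norm of the approximate solutions controls their higher
derivatives uniformly in $\ep$. We prove a local version of this criterion for the
norm of $e$ in $L^{(n+2)/2}$, using an integrated form of the Bochner computation
of \cite{CS}.

The second part shows that small energy makes this Serrin norm small. We take
counterexamples of nearly minimal size, with energy and anisotropy tending to
zero, and divide their energy densities by the small energy level. Minimality
gives a lower density bound for the limit measure. The limit obeys the
monotonicity formula, although the solutions do not. After further rescaling it
is therefore carried by a plane of codimension two. We then use the slicing
argument by which Lin \cite{Lin} and Lin-Wang \cite{LW} extract harmonic spheres,
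which is related to Allard's constancy lemma \cite{Al}. In our normalization it
yields a nonzero, nonnegative, integrable subharmonic function on $\R^2$, and
there is no such function.

\begin{remark}
(i) Under \eqref{cordes}, Struwe's computation loses a factor $(r/\rho)^{C\delta}$
between the scales $r$ and $\rho$. Thus Theorem \ref{thm1} does not follow by
perturbing the proof in \cite{CS}, however small $\delta$ is.

(ii) For solutions independent of time, Theorem \ref{thm1} gives a H\"older
estimate which is uniform in $\ep$. This is an estimate of the kind proved in
\cite{CL}, now without minimality but under \eqref{cordes}.
\end{remark}

Theorem \ref{thm1} leads to convergence of the approximation through
singularities, and to global existence for every closed target.

\begin{theorem}\label{thm2}
Assume \eqref{cordes} with $\delta=\delta(n,L)>0$ small enough.

(i) Let $u_k$ be $\ep_k$-solutions on an open set $\mathcal U$, where
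$0\le\ep_k\to0$, with energy densities bounded in $L^1_{loc}(\mathcal U)$. Then a
subsequence converges weakly in $H^1_{loc}(\mathcal U)$ to a weak solution $u$ of
\eqref{flow}. There is a relatively closed set $\Sigma\subset\mathcal U$ of
locally finite $\mathcal P^n$ measure such that $u$ is smooth in
$\mathcal U\setminus\Sigma$ and $\nabla u_k\to\nabla u$ in
$L^2_{loc}(\mathcal U\setminus\Sigma)$.

(ii) For every $u_0\in H^1(\T^n;N)$ there is a weak solution
$u\in C([0,\infty);L^2)$ of \eqref{flow} with $u(0)=u_0$ and
\[
E(u(t))+\int_0^t\!\!\int_{\T^n}|\pa_tu|^2\,dxds\le E(u_0)\qquad\text{for all }t\ge0 .
\]
It is smooth off a closed set $\Sigma\subset\T^n\times(0,\infty)$ of locally finite
$\mathcal P^n$ measure, and every time slice of $\Sigma$ has finite
$\mathcal H^{n-2}$ measure.
\end{theorem}

Part (ii) needs one more step. When $A$ depends on $u$, system \eqref{GL} is itself
quasilinear with quadratic growth, and we do not know that its solutions stay
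smooth. We obtain global smooth solutions by changing the isometric embedding of
$N$ with a rapid twist, as in Nash's construction \cite{Na}.

Ellipticity alone is not enough for Theorem \ref{thm1} or Theorem \ref{thm2}(i).

\begin{theorem}\label{thm3}
Let $n\ge4$. There are an $8$-dimensional torus $N\subset\R^{16}$ and a smooth
positive definite $A$, equal to $I$ outside a compact set, for which the following
sequences of smooth solutions of $\cE u=0$ with values in $N$ exist.

(i) Maps $u_k:\R^n\to N$ with $\int_{B_1}|\nabla u_k|^2dx\to0$, whose oscillation
on $B_{1/k}$ is a positive constant.

(ii) Maps $u_k:\T^n\to N$ which converge weakly in $H^1$ to a smooth map that is
not a critical point of $E$.
\end{theorem}

These maps are time-independent $\ep$-solutions for every $\ep\ge0$. As in the
example of Giusti-Miranda \cite{GM}, we choose the maps first and fit the
coefficients to them. For $n=4$ the energy in (i) concentrates on a line. In (ii)
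we use a periodic array of such lines with the critical spacing of
Cioranescu-Murat \cite{CM}.

\begin{remark}
The constant $\delta$ comes from a compactness argument and is not explicit. We do
not decide whether \eqref{flow} has global weak solutions for every elliptic $A$
when $n\ge4$. Theorem \ref{thm3} shows that energy bounds alone do not allow one to
pass to the limit in \eqref{GL} in that generality.
\end{remark}

Section \ref{sec2} contains the uniform estimates under a Serrin type condition.
Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec3},
\ref{sec4} and \ref{sec5}. We use the linear $L^q$ and Schauder estimates for
parabolic systems, as found in \cite{LSU}, without further reference.

\section{Uniform estimates}\label{sec2}

In this section we assume \eqref{cordes} with $\delta\le1/2$. The letters $c$ and
$C$ denote positive constants depending only on $n$ and $L$.

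Choose $d_0>0$ so that the nearest point projection $\pi$ onto $N$ is smooth, and
$F=d^2/2$, on $\{d\le d_0\}$. We extend $\Pi$ to $\R^L$ by
$\Pi(u)=\chi(d(u))\Pi(\pi(u))$, where $0\le\chi\le1$ is smooth, equals $1$ near
$0$, and vanishes on $[d_0,\infty)$. The letter $\Lambda\ge1$ denotes a constant
which may depend on $(n,N,F,A)$, but not on $\ep$ or on the solution. It is
enlarged finitely many times in this section and is fixed afterwards. We require
from the start that
\begin{equation}\label{Lambda}
\begin{gathered}
|DA|+|D\Pi|\le\Lambda,\qquad F\ge\Lambda^{-1}\ \text{ on }\{d\ge d_0\},\\
|(I-\Pi(a))(b-a)|\le\Lambda|b-a|^2\quad\text{for }a,b\in N .
\end{gathered}
\end{equation}

Every $\ep$-solution satisfies
\[
\pa_tu=\cE u-f,\qquad\Pi(u)f=0,
\]
where $f=\ep^{-2}DF(u)$ if $\ep>0$ and $f=(I-\Pi(u))\cE u$ if $\ep=0$. When $\ep=0$
we read $\ep^{-2}F(u)$ as $0$. The rescaled map $u(x_0+rx,t_0+r^2t)$ is an
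$(\ep/r)$-solution. This rescaling preserves $\Theta$ and the norm of $e$ in
$L^m$, where
\[
m=(n+2)/2 .
\]

We begin with the balance laws and the tangential equation.

\begin{lemma}\label{lem21}
Every $\ep$-solution satisfies
\begin{align}
\pa_te+|\pa_tu|^2&=\pa_\beta(\pa_tu\cdot W_{p_\beta}),\label{energy}\\
\pa_\alpha e+\pa_tu\cdot\pa_\alpha u&=\pa_\beta(\pa_\alpha u\cdot W_{p_\beta}).\label{stress}
\end{align}
For all smooth compactly supported $\varphi$ and $\zeta$ we have
\begin{gather}
\iint\big[\pa_tu\cdot\Pi(u)\varphi+W_p\cdot\nabla(\Pi(u)\varphi)
+W_u\cdot\Pi(u)\varphi\big]=0,\label{tang}\\
\iint|\pa_tu|^2\zeta^2\le C\iint e\,\big(|\nabla\zeta|^2+|\zeta\,\pa_t\zeta|\big).\label{cacc}
\end{gather}
\end{lemma}

\begin{proof}
Let $\pa$ be a first derivative in $x$ or $t$. Then
\[
\pa\big(W(u,\nabla u)\big)=\pa_\beta(\pa u\cdot W_{p_\beta})-\cE u\cdot\pa u,
\qquad\pa\big(\ep^{-2}F(u)\big)=f\cdot\pa u .
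\]
Adding these gives \eqref{energy} and \eqref{stress}. Identity \eqref{tang} follows
from $\Pi(u)f=0$. For \eqref{cacc}, multiply \eqref{energy} by $\zeta^2$ and use
$|W_p|^2\le Ce$.
\end{proof}

Next we set
\[
g=\tfrac12|\nabla u|^2+\ep^{-2}F(u),\qquad H=|\nabla^2u|^2+|f|^2,\qquad h=\cE u-\Delta u .
\]
Since $\pa_\alpha g=\nabla u\cdot\nabla\pa_\alpha u+f\cdot\pa_\alpha u$, we have
\begin{equation}\label{basic}
|e-g|\le\delta g,\qquad|\nabla g|^2\le CgH,\qquad
|h|^2\le C\delta^2|\nabla^2u|^2+\Lambda g^2 .
\end{equation}

\begin{lemma}\label{lem22}
If $\delta$ is small in terms of $n$ and $L$, every $\ep$-solution satisfies
\begin{equation}\label{bochner}
(\pa_t-\Delta)g+cH\le\Lambda g^2+\pa_\alpha(h\cdot\pa_\alpha u).
\end{equation}
\end{lemma}

\begin{proof}
We first show that the singular term satisfies
\begin{equation}\label{stiff}
-\nabla f\cdot\nabla u\le\Lambda\big(|f|g+g^2\big).
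\end{equation}
Where $d(u)<d_0$, we have $u=\bar u+\ep^2f$ with $\bar u=\pi(u)$, and $f$ is normal
to $N$ at $\bar u$. This includes the case $\ep=0$. Differentiating
$f\cdot\pa_\alpha\bar u=0$, we obtain
\[
\nabla f\cdot\nabla u=\ep^2|\nabla f|^2-f\cdot\Delta\bar u .
\]
The normal part of $\Delta\bar u$ is the second fundamental form of $N$ applied to
$(\pa_\alpha\bar u,\pa_\alpha\bar u)$. This proves \eqref{stiff} at these points.
Where $d(u)\ge d_0$, we have $\ep^{-2}\le\Lambda g$ by \eqref{Lambda}, and
\eqref{stiff} follows from the boundedness of $D^2F$.

The equation reads $\pa_tu-\Delta u=h-f$. Hence
\[
(\pa_t-\Delta)\tfrac12|\nabla u|^2+|\nabla^2u|^2
=\pa_\alpha(h\cdot\pa_\alpha u)-h\cdot\Delta u-\nabla f\cdot\nabla u .
\]
If $\ep>0$, we add the identity
\[
(\pa_t-\Delta)\big(\ep^{-2}F(u)\big)+|f|^2=f\cdot h-\nabla f\cdot\nabla u .
\]
If $\ep=0$, we use instead $|f|\le|\Delta u|+|h|$, which gives
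$H\le C|\nabla^2u|^2+\Lambda g^2$. In both cases \eqref{bochner} follows from
\eqref{basic}, \eqref{stiff} and Young's inequality.
\end{proof}

We can now prove the Serrin type criterion.

\begin{prop}\label{prop}
There are $\delta_1,c_1>0$, depending only on $n$ and $L$, such that the following
holds with $\kappa=c_1/\Lambda$. If $\delta\le\delta_1$ and an $\ep$-solution
satisfies $\|e\|_{L^m(Q_r(z))}\le\kappa$, then
\[
r^{2-\frac{n+2}{q_0}}\|e\|_{L^{q_0}(Q_{r/2}(z))}
+r^{2-n}\int_{Q_{r/2}(z)}\big(H+|\pa_tu|^2\big)\le C\,\Theta(z,r).
\]
\end{prop}

\begin{proof}
By scaling we take $Q_r(z)=Q_1$. We may assume $g>0$, since otherwise we can work
with $g+s$ and let $s\downarrow0$. Let $1\le q\le q_0$ and
$\zeta\in C_c^\infty(Q_1)$, and multiply \eqref{bochner} by $g^{q-1}\zeta^2$. By
\eqref{basic},
\begin{align*}
\int g^{q-1}\zeta^2\Delta g&\le C\int g^{q-\frac12}H^{\frac12}|\zeta||\nabla\zeta|,\\
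\int g^{q-1}\zeta^2\pa_\alpha(h\cdot\pa_\alpha u)
&\le C\int|h|\big(g^{q-1}H^{\frac12}\zeta^2+g^{q-\frac12}|\zeta||\nabla\zeta|\big).
\end{align*}
We apply Young's inequality and the bound for $h$ in \eqref{basic}. If $\delta_1$
is small, all the terms containing $H$ are absorbed on the left. The function
$\psi=g^{q/2}\zeta$ satisfies
$|\nabla\psi|^2\le Cg^{q-1}H\zeta^2+2g^q|\nabla\zeta|^2$. Therefore
\[
X:=\sup_t\int\psi^2+\iint\big(|\nabla\psi|^2+g^{q-1}H\zeta^2\big)
\le C\Lambda\iint g\psi^2+C\iint g^q\big(|\nabla\zeta|^2+|\zeta\,\pa_t\zeta|\big).
\]
The parabolic Sobolev inequality gives $\|\psi\|_{L^{2(n+2)/n}}^2\le CX$, so that
\[
\iint g\psi^2\le\|g\|_{L^m(Q_1)}\|\psi\|_{L^{2(n+2)/n}}^2\le C\kappa X .
\]
For small $c_1$ this term is absorbed as well. Thus the norm of $g$ in
$L^{q(n+2)/n}$ on a smaller cylinder is bounded by its norm in $L^q$ on a larger
one. Starting from $q=1$, we reach the exponent $q_0$ in finitely many steps. The
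case $q=1$ also bounds the integral of $H$, and \eqref{cacc} bounds that of
$|\pa_tu|^2$.
\end{proof}

\section{Small-energy regularity}\label{sec3}

In this section we prove Theorem \ref{thm1} by contradiction. We will use the
following theorem on measures.

\begin{lemma}[Preiss \cite{Pr}]\label{preiss}
Let $\nu$ be a Radon measure on $\R^n$ and $j$ a positive integer. Suppose that
$\lim_{r\to0}r^{-j}\nu(B_r(x))$ exists and is positive and finite for $\nu$-a.e.\
$x$. Then $\nu$ is $j$-rectifiable. In particular, for $\nu$-a.e.\ $x$ the measures
$r^{-j}\nu(x+r\,\cdot)$ converge as $r\to0$ to a positive multiple of
$\mathcal H^j$ restricted to a $j$-plane through the origin.
\end{lemma}

Our first task is to select the counterexamples.

\begin{lemma}\label{lem32}
Suppose that Theorem \ref{thm1} fails. Then there are $(N_k,F_k,A_k)$ satisfying
\eqref{cordes} with $\delta_k\to0$, numbers $\lambda_k>0$ with
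$\Lambda_k^2\lambda_k\to0$, and $\ep_k$-solutions $u_k$ defined near
$\overline Q_1$, with the following properties. The measures
$\mu_k=\lambda_k^{-1}e_k\,dxdt$ satisfy
\begin{equation}\label{bad}
\mu_k(Q_1)\le1,\qquad\|e_k\|_{L^m(Q_{1/2})}>\kappa_k .
\end{equation}
Whenever $Q_r(z)\subset Q_1$, $r\le1/2$ and $\mu_k(Q_r(z))\le r^n$, we have
\begin{equation}\label{minimal}
r^{2-\frac{n+2}{q_0}}\|e_k\|_{L^{q_0}(Q_{r/4}(z))}+r^{2-n}\int_{Q_{r/4}(z)}H_k\le C\lambda_k .
\end{equation}
Here $\Lambda_k$ and $\kappa_k=c_1/\Lambda_k$ are the constants of Section
\ref{sec2} for $(N_k,F_k,A_k)$.
\end{lemma}

\begin{proof}
Let $\delta_k=\min\{\delta_1,1/k\}$. By Proposition \ref{prop}, there is a triple
$(N_k,F_k,A_k)$ with $|A_k-I|\le\delta_k$ for which the implication
\[
\Theta(z,r)\le\eta\quad\Longrightarrow\quad\|e\|_{L^m(Q_{r/2}(z))}\le\kappa_k
\]
is false for every $\eta>0$. Put $\lambda_k=(k\Lambda_k)^{-4}$, and take a solution
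and a cylinder violating the implication with $\eta=\lambda_k$. Consider all the
cylinders inside this one which also violate it. Since $e$ is bounded, their radii
have a positive infimum. Choose one whose radius is less than twice the infimum,
and rescale it to $Q_1$. Then \eqref{bad} holds, and the implication is true for
all $Q_r(z)\subset Q_1$ with $r\le1/2$. Proposition \ref{prop} now gives
\eqref{minimal}.
\end{proof}

We fix such a sequence for the rest of the section, and pass to subsequences
without relabelling. The letter $K$ denotes constants which may depend on the
sequence but not on $k$. By \eqref{cacc} we may assume that
\[
\mu_k\rightharpoonup\mu,\qquad\lambda_k^{-1}|\pa_tu_k|^2dxdt\rightharpoonup\gamma
\]
as Radon measures on $Q_1$. Define
\[
\Sigma=\big\{z\in Q_1:\ \mu(\overline Q_r(z))\ge r^n\text{ whenever }r\le1/2
\text{ and }\overline Q_r(z)\subset Q_1\big\}.
\]
This set is relatively closed. By \eqref{minimal},
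\begin{equation}\label{off}
\lambda_k^{-1}e_k\text{ is bounded in }L^{q_0}_{loc}(Q_1\setminus\Sigma),\qquad
\lambda_k^{-1}H_k\text{ is bounded in }L^1_{loc}(Q_1\setminus\Sigma).
\end{equation}
Since $q_0>m$ and $\lambda_k/\kappa_k\to0$, it follows from \eqref{bad} that
$\Sigma$ meets $\overline Q_{1/2}$.

The next lemma shows that the part of $\mu$ outside $\Sigma$ does not blow up near
$\Sigma$.

\begin{lemma}\label{lem33}
We have $\mu\le K\,dxdt$ on $Q_{3/4}\setminus\Sigma$. Consequently
$\mu(\Sigma\cap Q_{3/4})>0$.
\end{lemma}

\begin{proof}
Let $a_k$ be the mean of $u_k$ on $Q_{7/8}$, and let
$v_k=\lambda_k^{-1/2}(u_k-a_k)$. By \eqref{bad} and \eqref{cacc}, $v_k$ is bounded
in $H^1(Q_{7/8})$. We may assume that $v_k\to v$ weakly in $H^1$ and strongly in
$L^2$. By \eqref{off} and interpolation, $\nabla v_k\to\nabla v$ in
$L^2_{loc}(Q_{7/8}\setminus\Sigma)$. Thus it suffices to bound $\nabla v$ and the
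limit of $\sigma_k^2$, where
\[
\sigma_k=\big(\lambda_k^{-1}\ep_k^{-2}F_k(u_k)\big)^{1/2},\qquad
\|\sigma_k\|_{L^2(Q_1)}\le1 .
\]

Suppose first that $\ep_k\to0$. We have $\int F_k(u_k)\le\ep_k^2\lambda_k$, and at
each point either $F_k=d_k^2/2$ or $F_k\ge\Lambda_k^{-1}$. Hence
$\lambda_k^{-1/2}d_k(u_k)\to0$ in measure. In particular
$d_k(a_k)\le K\lambda_k^{1/2}$, so we may replace $a_k$ by a nearest point of
$N_k$. We may also assume that $\Pi_k(a_k)$ converges to an orthogonal projection
$\Pi_\infty$. By \eqref{Lambda},
\begin{gather*}
|(I-\Pi_k(a_k))v_k|\le\lambda_k^{-1/2}d_k(u_k)+4\Lambda_k\lambda_k^{1/2}|v_k|^2,\\
|\Pi_k(u_k)-\Pi_k(a_k)|\le\Lambda_k\lambda_k^{1/2}|v_k| .
\end{gather*}
Thus $v=\Pi_\infty v$, and $\Pi_k(u_k)\to\Pi_\infty$ in $L^2$. Divide \eqref{tang} by
$\lambda_k^{1/2}$. The terms which are quadratic in $\nabla u_k$ are then
$O(\Lambda_k\lambda_k^{1/2})$, and in the limit $\pa_tv=\Delta v$ in all of
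$Q_{7/8}$. So $\nabla v$ is bounded on $Q_{3/4}$. Moreover, distinguishing the
sets $\{d<d_0\}$ and $\{d\ge d_0\}$, we have
\[
\ep^{-2}F(u)\le\ep^2\big(|f|^2+\Lambda e^2\big).
\]
By \eqref{off}, $\sigma_k\to0$ in $L^2_{loc}(Q_1\setminus\Sigma)$.

Suppose next that $\inf\ep_k>0$. The function $F_k^{1/2}$ is $1$-Lipschitz, so
\[
\sigma_k(z)\le\sigma_k(z')+K|v_k(z)-v_k(z')| .
\]
Averaging in $z'$ gives $\sigma_k\le K(1+|v_k|)$. We also have
$\lambda_k^{-1/2}|f_k|\le K\sigma_k$. Dividing \eqref{GL} by $\lambda_k^{1/2}$ and
passing to the limit, we obtain
\[
|\pa_tv-\Delta v|\le K(1+|v|)\qquad\text{in }Q_{7/8}.
\]
By the interior $L^q$ estimates, $v$ and $\nabla v$ are bounded on $Q_{3/4}$. Hence
so is the limit of $\sigma_k^2$.

This proves the first assertion. For $z\in\Sigma\cap\overline Q_{1/2}$ and small
$r$ it gives $\mu(\Sigma\cap\overline Q_r(z))\ge r^n-Kr^{n+2}>0$.
\end{proof}

At each fixed scale, the error in Struwe's monotonicity formula \cite{St} tends to
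zero as $k\to\infty$. This yields an upper density bound for the limit.

\begin{lemma}\label{lem34}
We have $\mu(Q_r(z_0))\le Cr^n$ for all $z_0\in Q_{3/4}$ and $r<1/16$.
\end{lemma}

\begin{proof}
Let $z_0=(x_0,t_0)$, and let $\zeta\in C_c^\infty(Q_{1/8}(z_0))$ equal $1$ on
$Q_{1/16}(z_0)$. For $t\le t_0+r^2$ put
\[
s=t_0+2r^2-t,\qquad\Gamma=s^{1-n/2}\exp\Big(-\frac{|x-x_0|^2}{4s}\Big),\qquad
\phi=\zeta^2\Gamma .
\]
We multiply \eqref{energy} by $\phi$ and \eqref{stress} by $\pa_\alpha\phi$, and
replace $W_{p_\beta}$ by $\pa_\beta u$. Omitting the index $k$ on $u$ and $e$, we
find
\begin{align*}
\frac d{dt}\int\phi e
&=\int\big[(\pa_t\phi+\Delta\phi)e-\phi|\pa_tu|^2
-2\pa_\alpha\phi\,\pa_tu\cdot\pa_\alpha u
-\pa_{\alpha\beta}\phi\,\pa_\alpha u\cdot\pa_\beta u\big]+\mathcal R_k\\
&\le\int\Big[(\pa_t\phi+\Delta\phi)e
+\Big(\frac{\pa_\alpha\phi\,\pa_\beta\phi}{\phi}-\pa_{\alpha\beta}\phi\Big)
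\pa_\alpha u\cdot\pa_\beta u\Big]+\mathcal R_k .
\end{align*}
By \eqref{bad} and \eqref{cacc}, the error satisfies
$\int|\mathcal R_k|\,dt\le C_r\delta_k\lambda_k$, with $C_r$ independent of $k$. In
$Q_{1/16}(z_0)$ the last integrand equals
\[
s^{-1}\Gamma\big(\tfrac12|\nabla u|^2-e\big)\le C_r\delta_ke .
\]
Elsewhere we have $|x-x_0|\ge1/16$ or $s\ge1/256$, and the integrand is at most
$Ce$. Hence $\int\phi e\,dx\le(C+C_r\delta_k)\lambda_k$ for all $t\le t_0+r^2$.
Since $\phi\ge cr^{2-n}$ on $Q_r(z_0)$, we get
$\mu_k(Q_r(z_0))\le(C+C_r\delta_k)r^n$. Now let $k\to\infty$.
\end{proof}

By a \emph{blow-up sequence} we mean a sequence obtained from a subsequence of
$(u_k)$ by parabolic rescalings, with centres in a compact subset of $Q_1$ and
scales tending to zero, and by a rotation in $x$. We keep the notation $u_k$,
$e_k$ and $\mu_k=\lambda_k^{-1}e_k\,dxdt$, with the same numbers $\lambda_k$. The
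domains of a blow-up sequence exhaust $\R^{n+1}$. For any fixed cylinder $Q_r(z)$
and all large $k$, the bound $\mu_k(Q_r(z))\le r^n$ still implies \eqref{minimal}.

We write $x=(x',y)\in\R^2\times\R^{n-2}$.

\begin{lemma}\label{lem35}
There are a blow-up sequence and a number $\theta>0$ such that $\mu_k$ converges
to $\theta\,dydt$ on the plane $\{x'=0\}$, and
\[
\lambda_k^{-1}\big(|\nabla_yu_k|^2+|\pa_tu_k|^2\big)\to0\qquad\text{in }L^1_{loc}(\R^{n+1}).
\]
\end{lemma}

\begin{proof}
For $a>0$, let $Z_a$ be the set of $z\in Q_{3/4}$ with
$\limsup_{r\to0}r^{2-n}\gamma(Q_r(z))>a$. By Vitali's lemma, for each small
$\rho$ it is covered by cylinders centred in $Z_a$ with radii $r_i\le\rho$ and
$\sum r_i^{n-2}\le K/a$. Lemma \ref{lem34} gives $\mu(Z_a)\le K\rho^2/a$, so
$\mu(Z_a)=0$. By Lemma \ref{lem33} there is thus a point
$z_0\in\Sigma\cap Q_{3/4}$ with
\[
r^{2-n}\gamma(Q_r(z_0))\to0\qquad\text{as }r\to0 .
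\]

Rescale $\mu$ about $z_0$ at scale $r$ and multiply it by $r^{-n}$. By Lemma
\ref{lem34}, these measures converge along a sequence $r\to0$ to a measure $\mu'$,
which is nonzero because $z_0\in\Sigma$. By Lemma \ref{lem33}, the part of $\mu$
outside $\Sigma$ disappears in this limit. So every point of $\spt\mu'$ is a limit
of points of the rescaled sets $\Sigma$, and
\begin{equation}\label{lower}
\mu'(\overline Q_R(z))\ge R^n\qquad\text{for all }z\in\spt\mu',\ R>0 .
\end{equation}
A diagonal choice gives a blow-up sequence with $\mu_k\rightharpoonup\mu'$ and
$\lambda_k^{-1}|\pa_tu_k|^2\to0$ in $L^1_{loc}$. By \eqref{energy}, $\pa_t\mu'=0$.
Hence $\mu'=\nu\otimes dt$ for a Radon measure $\nu$ on $\R^n$.

Let $0\le\chi\in C_c^\infty(\R)$ have integral $1$, and let $M_{\alpha\beta}$ be a
weak limit of the measures
$\lambda_k^{-1}\big(\int\chi(t)\,\pa_\alpha u_k\cdot\pa_\beta u_k\,dt\big)dx$. From
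\eqref{stress} and $\delta_k\to0$ we obtain
\begin{equation}\label{stat}
\pa_\alpha\nu=\pa_\beta M_{\alpha\beta},\qquad M\ge0,\qquad\tr M\le2\nu .
\end{equation}
Test this identity with $(x-x_0)\,b(|x-x_0|/r)$, where $b\ge0$ is smooth,
nonincreasing, compactly supported and constant near $0$. For
$J(r)=\int b(|x-x_0|/r)\,d\nu$ we find $nJ-rJ'\le2J$. It follows that
$r^{2-n}\nu(B_r(x_0))$ is nondecreasing in $r$. Its limit as $r\to0$ therefore
exists and is finite, and by \eqref{lower} it is positive on $\spt\nu$.

We apply Lemma \ref{preiss} with $j=n-2$. After a rotation and a second diagonal
choice, we have a blow-up sequence for which $\lambda_k^{-1}|\pa_tu_k|^2\to0$ in
$L^1_{loc}$ and $\mu_k\rightharpoonup\nu\otimes dt$, where now $\nu=\theta\,dy$ on
$\{x'=0\}$. Relations \eqref{stat} hold for this sequence too, and $M$ is carried
by $\{x'=0\}$. Testing with $\varphi(x)(x',0)$, $\varphi\in C_c^\infty(\R^n)$, we get
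$M_{11}+M_{22}=2\nu$. Hence $M_{\alpha\alpha}=0$ for each $\alpha\ge3$. As $\chi$ and
the weak limit $M$ were arbitrary, $\lambda_k^{-1}|\nabla_yu_k|^2\to0$ in
$L^1_{loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that the theorem fails, and take the sequence of Lemma \ref{lem35}. We
denote discs in $\R^2$ by $D_r(x')$. For $w=(y,t)$ we put
$P_r(w)=B^{n-2}_r(y)\times(t-r^2,t+r^2)$, so that $|P_r|=|P_1|r^n$. Centres at the
origin are omitted.

\textbf{Step 1.} We choose a slice. The functions
\[
\alpha_k(w)=\lambda_k^{-1}\int_{D_2}e_k\,dx',\qquad
\beta_k(w)=\lambda_k^{-1}\int_{D_2}\big(|\nabla_yu_k|^2+|\pa_tu_k|^2\big)dx'
\]
satisfy $\|\alpha_k\|_{L^1(P_2)}\le K$ and $\|\beta_k\|_{L^1(P_2)}\to0$. By the weak
$L^1$ estimate for the parabolic maximal function, there are points $w_k\in P_1$
with
\begin{equation}\label{slice}
\sup_{0<r\le1}r^{-n}\int_{P_r(w_k)}\alpha_k\le K,\qquad
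\sup_{0<r\le1}r^{-n}\int_{P_r(w_k)}\beta_k\to0 .
\end{equation}
We may assume that $w_k$ converges.

\textbf{Step 2.} We choose a scale. The function
\[
\Phi_k(r)=\max_{|x'|\le1}r^{-n}\mu_k\big(D_r(x')\times P_r(w_k)\big),\qquad0<r\le1,
\]
is continuous. It tends to $0$ as $r\to0$, since $u_k$ is smooth. For fixed $r$ we
have $\liminf_k\Phi_k(r)\ge\theta|P_1|$. Hence there are $r_k\to0$ with
\[
\Phi_k(r_k)=\theta_0:=\min\{1,\theta|P_1|/2\}.
\]
Let the maximum be attained at $x_k'$. We claim that $x_k'\to0$. Otherwise a
subsequence of $(x_k',w_k)$ tends to a point off the plane $\{x'=0\}$. Near that
point $\mu_k\to0$, so $\lambda_k^{-1}e_k$ is bounded in $L^{q_0}$ there by
\eqref{minimal}. H\"older's inequality would then give
$\theta_0\le Kr_k^{2-(n+2)/q_0}\to0$.

\textbf{Step 3.} We rescale about $(x_k',w_k)$ at scale $r_k$, which gives another
blow-up sequence. By \eqref{slice}, for every $R$ and all large $k$,
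\[
\mu_k(D_{1/r_k}\times P_R)\le KR^n,
\]
and $\lambda_k^{-1}(|\nabla_yu_k|^2+|\pa_tu_k|^2)\to0$ in $L^1_{loc}$. By Step 2,
\begin{equation}\label{level}
\mu_k(D_1(x')\times P_1)\le\theta_0=\mu_k(D_1\times P_1)\qquad\text{for }|x'|\le1/(2r_k).
\end{equation}
Let $\hat\mu$ be a weak limit of $\mu_k$. By \eqref{energy}, and by \eqref{stress}
with $\alpha\ge3$, we have $\pa_t\hat\mu=0$ and $\nabla_y\hat\mu=0$. Therefore
\[
\hat\mu=\bar\mu\otimes dydt,\qquad0<\bar\mu(\R^2)<\infty .
\]

By \eqref{level}, estimate \eqref{minimal} applies to each cylinder $Q_1(x',0,0)$
once $k$ is large. On compact subsets of $\R^2\times P_{1/4}$ we thus have
$\int g_k^2\le K\lambda_k^2$ and $\int H_k\le K\lambda_k$. Using \eqref{basic}, we
obtain on these sets
\[
\lambda_k^{-1}\Lambda_k\int g_k^2\to0,\qquad\lambda_k^{-1}\int|h_k||\nabla u_k|\to0 .
\]
Moreover $\lambda_k^{-1}g_k\,dxdt\rightharpoonup\hat\mu$. Dividing \eqref{bochner}
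by $\lambda_k$, we conclude that $(\pa_t-\Delta)\hat\mu\le0$ in $\R^2\times P_{1/4}$.
This means that $\Delta\bar\mu\ge0$ in $\R^2$. Every mollification of $\bar\mu$ is
then a nonnegative integrable subharmonic function, and it vanishes by the mean
value inequality on large discs. So $\bar\mu=0$, which is a contradiction.
\end{proof}

\section{Convergence and global existence}\label{sec4}

In this section we prove Theorem \ref{thm2}. The following lemma provides the
approximate solutions.

\begin{lemma}\label{lem41}
Assume \eqref{cordes} with $\delta=\delta(n,L)$ small. There are an isometric
embedding $\iota:\R^L\to\R^{3L}$, a density
$\widetilde W(U,p)=\frac12\widetilde A(U)p\cdot p$ with
$|\widetilde A-I|\le C\delta$, and an admissible potential for $\iota(N)$, with the
following properties.

(i) $\widetilde W(\iota(u),\nabla\iota(u))=W(u,\nabla u)$ for every map $u$ into $N$.

(ii) For every $\ep>0$ and every smooth initial map from $\T^n$ into the convex
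hull of $\iota(N)$, the corresponding system \eqref{GL} has a global smooth
solution.
\end{lemma}

\begin{proof}
Let $\omega\ge1$ be a large number, to be fixed below. We write
$U=(v,w)\in\R^L\times\mathbb C^L$ and set
\[
\iota(u)=\tfrac1{\sqrt2}\big(u,\ \omega^{-1}e^{i\omega u^1},\dots,\omega^{-1}e^{i\omega u^L}\big).
\]
This is an isometric embedding. If $U=\iota(u)$, then $\nabla u=J$, where
$J^j=2\,\mathrm{Im}(\omega\overline{w^j}\,\nabla w^j)$. Choose $R_0$ with
$N\subset\{|v|<R_0\}$. Let $0\le\chi_1,\chi_2\le1$ be cutoff functions, independent
of $\omega$, such that $\chi_1$ is supported in $\{|v|<R_0\}$ and equals $1$ on
$N/\sqrt2$, while $\chi_2$ is supported in $\{|\zeta|<2\sqrt L\}$ and equals $1$ on
$\{|\zeta|\le\sqrt L\}$. Define
\[
\widetilde W=\tfrac12|\nabla U|^2
+\tfrac12\chi_1(v)\chi_2(\omega w)\big(A(\sqrt2\,v)-I\big)J\cdot J .
\]
Then (i) holds. The second term has the form
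$\frac12B(v,\omega w)\nabla w\cdot\nabla w$, where $B(v,\zeta)$ is independent of
$\omega$ and satisfies
\[
|B|+|D_\zeta B|\le C\delta,\qquad|D_vB|\le K .
\]
In this proof $K$ may depend on $N$ and $A$, but not on $\omega$ or $\ep$. We take
the potential to be constant outside the convex set
\[
\mathcal C=\{|v|\le R_0,\ |w|\le2\sqrt L/\omega\},
\]
whose interior contains $\iota(N)$.

System \eqref{GL} is strongly parabolic. It has a local smooth solution, which can
be continued as long as $U$ and $\nabla U$ stay bounded in a H\"older norm. Where
$U\notin\mathcal C$ the system is the heat equation. The maximum principle for
$|v|^2$ and $|w|^2$ therefore shows that $U$ stays in $\mathcal C$.

Write the system as $\pa_tU-\Delta U=h-f$. Here $f$ is bounded for fixed $\ep$, and
\[
|h|\le C\delta\big(|\nabla^2w|+\omega|\nabla w|^2\big)+K|\nabla w||\nabla U| .
\]
Integration by parts on $\T^n$ gives
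$\|\nabla\varphi\|_{L^{2q_0}}^2\le C\|\varphi\|_{L^\infty}\|\nabla^2\varphi\|_{L^{q_0}}$.
Applying this to $w$ and to $U$, we get
\[
\|h\|_{L^{q_0}}\le\big(C\delta+K\omega^{-1/2}\big)\|\nabla^2U\|_{L^{q_0}} .
\]
We take $\delta$ small in terms of $n$ and $L$, and then $\omega$ large. In the
$L^{q_0}$ estimate of $\pa_tU$ and $\nabla^2U$ for the heat equation, whose constant
does not depend on the time interval, the term $h$ is then absorbed. So $U$ is
bounded in $W^{2,1}_{q_0}$ on every bounded interval of existence. Since
$q_0>n+2$, this bounds $U$ and $\nabla U$ in a H\"older norm, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) By \eqref{cacc}, $\nabla u_k$ and $\pa_tu_k$ are bounded in $L^2_{loc}$. Also
$d(u_k)\to0$ locally in measure. Hence a subsequence converges weakly in
$H^1_{loc}$, strongly in $L^2_{loc}$ and a.e.\ to a map $u$ into $N$. We may assume
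that $e_k\,dxdt\rightharpoonup\mu$. With $\eta$ from Theorem \ref{thm1}, let
\[
\Sigma=\big\{z\in\mathcal U:\ \mu(\overline Q_r(z))\ge\eta r^n\text{ whenever }
\overline Q_r(z)\subset\mathcal U\big\}.
\]
This set is relatively closed. Let $\mathcal K\subset\mathcal U$ be compact. A
maximal disjoint family of cylinders centred on $\Sigma\cap\mathcal K$ shows that,
for small $r$, this set is covered by $O(r^{-n})$ cylinders of radius $r$. In
particular $\mathcal P^n(\Sigma\cap\mathcal K)<\infty$.

Near each point outside $\Sigma$, Theorem \ref{thm1} applies to $u_k$ for large $k$.
By interpolation, $\nabla u_k\to\nabla u$ in $L^2_{loc}(\mathcal U\setminus\Sigma)$.
On this set we also have $\nabla u\in L^{2q_0}_{loc}$ and $\nabla^2u\in L^2_{loc}$.
We can pass to the limit in \eqref{tang} for $\varphi$ supported off $\Sigma$, so
\eqref{flow} holds a.e.\ there. Since the normal part of $\Delta u$ is quadratic in
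$\nabla u$, the equation can be written as
\[
\pa_tu-\Delta u-b(u)\nabla^2u=b_1(u)(\nabla u,\nabla u),\qquad|b|\le C\delta,
\]
with smooth $b$ and $b_1$. For small $\delta$, the operator on the left, with zero
initial data, is inverted by the same Neumann series in $L^2$ and in $L^{q_0}$.
Applying this to $\zeta u$ for a cutoff function $\zeta$, we find that
$u\in W^{2,1}_{q_0,loc}(\mathcal U\setminus\Sigma)$. Thus $u$ and $\nabla u$ are
H\"older continuous off $\Sigma$, and the Schauder estimates show that $u$ is smooth
there.

Now let $\varphi\in C_c^\infty(\mathcal U)$ have support $\mathcal K$. The covering
above gives smooth functions $0\le\psi_r\le1$ which vanish near
$\Sigma\cap\mathcal K$ and satisfy
\[
|\nabla\psi_r|\le C/r,\qquad|\{\psi_r\ne1\}|=O(r^2).
\]
Identity \eqref{tang} holds for $u$ with the test function $\psi_r\varphi$. The
term containing $\nabla\psi_r$ is bounded by a fixed multiple of
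$\|\nabla u\|_{L^2(\mathcal K\cap\{\psi_r\ne1\})}$, which tends to $0$ with $r$.
Hence \eqref{weak} holds for $Y=\Pi(u)\varphi$. For a general $Y$, we take for
$\varphi$ the mollifications of $Y$ and use dominated convergence.

(ii) By Lemma \ref{lem41}(i), we may replace $(N,W,u_0)$ by
$(\iota(N),\widetilde W,\iota(u_0))$. We decrease $\delta$ so that part (i) applies
in $\R^{3L}$. Let $u_{0,k}$ be mollifications of $u_0$, and choose $\ep_k\downarrow0$
so slowly that $\ep_k^{-2}\int F(u_{0,k})\,dx\to0$. Lemma \ref{lem41}(ii) gives
global $\ep_k$-solutions $u_k$ with these initial values. By \eqref{energy},
\[
\int_{\T^n}e_k(t)\,dx+\int_0^t\!\!\int_{\T^n}|\pa_tu_k|^2\,dxds
=\int_{\T^n}e_k(0)\,dx\longrightarrow E(u_0).
\]
A subsequence converges in $C([0,T];L^2)$ for every $T$, and weakly in $H^1$ at each
time. The limit $u$ has $u(0)=u_0$, and it satisfies the energy inequality by lower
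semicontinuity. By part (i) it is a weak solution, smooth off $\Sigma$.

Finally, $\mu(\T^n\times[t-r^2,t+r^2])\le2r^2E(u_0)$ for $r^2<t$. So there are at
most $2\eta^{-1}E(u_0)r^{2-n}$ disjoint closed balls of radius $r$ centred on the
slice of $\Sigma$ at time $t$. This bounds the $\mathcal H^{n-2}$ measure of the
slice, as Cheng \cite{Ch} did for $A=I$.
\end{proof}

\section{Counterexamples for large anisotropy}\label{sec5}

In this section we prove Theorem \ref{thm3}. We work first in four dimensions, with
coordinates $X=(x,y)\in\R^3\times\R$. We write $S^1=\R/2\pi\mathbb Z$ and
$\mathcal K_r=\{|x|\le r\}\times S^1$. The operator $\cE$ associated with the
coefficients $A$ is denoted by $\cE_A$.

The first lemma fits coefficients to a given embedding.

\begin{lemma}\label{lem51}
Let $v:\mathcal K_3\to\R^6$ be a smooth embedding. Let $G:\mathcal K_3\to\R^6$ and
$S:\mathcal K_3\to\R^{4\times4}$ be smooth and supported in $\mathcal K_2$, with
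\begin{equation}\label{S}
\tr S=0,\qquad\pa_\beta S_{\alpha\beta}=-G\cdot\pa_\alpha v .
\end{equation}
Then for every small $\sigma>0$ there is a smooth positive definite $A$ on $\R^6$,
equal to $I$ outside the $\sigma$-neighbourhood of $v(\mathcal K_2)$, such that
\[
\cE_Av=\Delta v-G\qquad\text{on }\mathcal K_3 .
\]
If $(v_j,S_j)\to(v,S)$ in $C^\infty$ and these pairs satisfy the same hypotheses,
then the same $\sigma$ can be used for large $j$, and $A_j\to A$ in $C^\infty$.
\end{lemma}

\begin{proof}
Let $p=\nabla v$, a $6\times4$ matrix of rank $4$. Denote by $\perp$ the projection
onto the normal space of the embedding, and put
\[
P=p\,(p^Tp)^{-1}S,\qquad\ell=2|p|^{-2}(G+\pa_\beta P_\beta)^\perp .
\]
Then $\pa_\alpha v\cdot P_\beta=S_{\alpha\beta}$ and $P\cdot p=\tr S=0$.

For small $\sigma$, the points $v(X)+\nu$, with $\nu$ normal at $X$ and
$|\nu|<\sigma$, form an embedded tube. Let $\chi=\chi(|\nu|)$ be a cutoff function
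equal to $1$ near $0$ and to $0$ for $|\nu|\ge\sigma/2$. On the tube we define
\[
A(v(X)+\nu)\,\xi\cdot\xi=\exp(\chi\,\ell\cdot\nu)\,
\Big|\xi+\chi\,\frac{P\cdot\xi}{|p|^2}\,p\Big|^2,\qquad\xi\in\R^{6\times4},
\]
and elsewhere we put $A=I$. This is smooth, because $P$ and $\ell$ are supported in
$\mathcal K_2$. It is positive definite, because $P\cdot p=0$ makes the linear map
inside the norm unipotent.

Along $v$ we have $W_p=Ap=p+P$ and $W=\frac12|p|^2$. Hence, by \eqref{S},
\[
\cE_Av\cdot\pa_\alpha v=\pa_\beta(\pa_\alpha v\cdot W_{p_\beta})-\pa_\alpha W
=\Delta v\cdot\pa_\alpha v+\pa_\beta S_{\alpha\beta}=(\Delta v-G)\cdot\pa_\alpha v .
\]
The derivative of $A$ at $v(X)$ in a normal direction $\nu$ is $(\ell\cdot\nu)A$.
Therefore
\[
(\cE_Av)^\perp=(\Delta v+\pa_\beta P_\beta)^\perp-\tfrac12|p|^2\ell=(\Delta v-G)^\perp .
\]
This proves the identity. The last assertion holds because the tubular coordinates
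and all the terms in the formula for $A$ depend continuously on $(v,S)$ in
$C^\infty$.
\end{proof}

We now choose the maps. Fix a radial function $0\le\varphi\in C_c^\infty(\{|x|<1\})$
with $\varphi(0)>0$ and $\int_{\R^3}\varphi=(2\pi)^3$. For a positive integer $j$ put
\[
R_j=2\pi j^2,\qquad\rho_j=j^{-3},\qquad T_j=\R^3/R_j\mathbb Z^3 .
\]
The mean of $\varphi$ on $T_j$ is $\rho_j^2$. Let $a_j$ and $b_j$ solve
\[
-\Delta a_j=\varphi-\rho_j^2,\qquad\int_{T_j}a_j=0,\qquad b_j-\Delta b_j=\varphi
\qquad\text{on }T_j .
\]
For $j=\infty$ we take $T_\infty=\R^3$, $\rho_\infty=0$, and the solutions which
decay at infinity, with no condition on the mean. Define
\[
v_j(x,y)=\big(a_j(x),\ \nabla a_j(x),\ b_j(x)e^{iy}\big)\in\R\times\R^3\times\mathbb C=\R^6 ,
\]
and let $\mathbf e_1$ be the first coordinate vector of $\R^6$.

\begin{lemma}\label{lem52}
The maps $v_j$ are uniformly bounded, and
\begin{equation}\label{vj}
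\sup_{j\le\infty}\int_{T_j}|\nabla v_j|^2dx<\infty,\qquad
R_j^{-3}\int_{T_j}|v_j|^2dx\to0 .
\end{equation}
For large $j$ and for $j=\infty$ there are smooth positive definite $A_j$ on $\R^6$
such that
\begin{equation}\label{eqvj}
\cE_{A_j}v_j=\rho_j^2\,\mathbf e_1\qquad\text{on }T_j\times S^1 .
\end{equation}
They equal $I$ outside a fixed compact set which does not contain $0$, and
$A_j\to A_\infty$ in $C^\infty$.
\end{lemma}

\begin{proof}
The Green function of $T_j$ is $R_j^{-1}\mathcal G(x/R_j)$, where
$\mathcal G(x)-(4\pi|x|)^{-1}$ is bounded on $[-3/4,3/4]^3$. Hence
\begin{equation}\label{green}
|a_j-a_\infty|=O(R_j^{-1})\qquad\text{uniformly on }[-R_j/2,R_j/2]^3 .
\end{equation}
The function $b_j$ is the periodization of $b_\infty$, which decays exponentially.
By the interior elliptic estimates, the $v_j$ are uniformly bounded and
$v_j\to v_\infty$ in $C^\infty(\mathcal K_3)$. The bounds \eqref{vj} follow from
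\eqref{green}, from $a_\infty=O(1/|x|)$, and from
\[
\int|\nabla a_j|^2=\int\varphi a_j,\qquad\int|\nabla^2a_j|^2\le\int\varphi^2,\qquad
\int\big(|\nabla b_j|^2+b_j^2\big)=\int\varphi b_j .
\]

The function $a_\infty$ is radial, its radial derivative is negative for $x\ne0$,
and its Hessian at the origin is $-\varphi(0)I/3$. Also $b_\infty>0$. Therefore
$v_\infty$ embeds $\mathcal K_3$, and so does $v_j$ for large $j$. We have
\[
\Delta v_j=\rho_j^2\,\mathbf e_1+G,\qquad G=-(\varphi,\nabla\varphi,\varphi e^{iy}).
\]
Moreover $G\cdot\pa_yv_j=0$, and for $\alpha\le3$
\[
-G\cdot\pa_\alpha v_j=\varphi\,\pa_\alpha a_j+\nabla\varphi\cdot\nabla\pa_\alpha a_j
+\varphi\,\pa_\alpha b_j .
\]
This function is independent of $y$ and supported in $\{|x|<1\}$. It is odd in $x$,
so its integral vanishes. Bogovski\u{\i}'s operator \cite{Bo} writes every such
function as the divergence of a field in $C_c^\infty(\{|x|<2\})$, linearly and
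continuously in $C^\infty$. This defines $S_{\alpha\beta}(x)$ for
$\alpha,\beta\le3$. We complete the matrix by
\[
S_{\alpha4}=S_{4\alpha}=0\quad(\alpha\le3),\qquad S_{44}=-S_{11}-S_{22}-S_{33}.
\]
Since $\pa_yS_{44}=0$, both conditions in \eqref{S} hold. This is the step which
needs a fourth dimension.

Lemma \ref{lem51} now gives coefficients $A_j\to A_\infty$ for which \eqref{eqvj}
holds on $\mathcal K_3$. Let $\bar a_2>\bar a_3>0$ be the values of $a_\infty$ on
$\{|x|=2\}$ and $\{|x|=3\}$. By \eqref{green}, the first component of $v_j$ is at
least $\bar a_2-o(1)$ on $\mathcal K_2$ and at most $\bar a_3+o(1)$ outside
$\mathcal K_3$. So if $\sigma$ is small and $j$ is large, then $A_j=I$ near $0$ and
near all the values which $v_j$ takes outside $\mathcal K_3$. As $G=0$ there,
\eqref{eqvj} holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
\textbf{Step 1.} We combine the $A_j$ into one energy. Let $s_k=2^{-k}$, and let
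$0\le\chi_k\le1$ be functions in $C_c^\infty(0,1)$ with disjoint supports, such that
$\chi_k=1$ near $s_k$. If $j_k\to\infty$ fast enough, the series
\[
\widehat A(v,s)=A_\infty(v)+\sum_k\chi_k(s)\big(A_{j_k}(v)-A_\infty(v)\big)
\]
converges in $C^\infty$. The sum is positive definite. It equals $A_{j_k}$ at
$s=s_k$ and $A_\infty$ at $s=0$, and $\pa_s\widehat A=0$ at these values of $s$.

Let $R_*>1+\sup_j\|v_j\|_{L^\infty}$. For maps $u=(v,s,\vartheta)$ into
$\{|v|<R_*\}\times\R\times S^1$ we set
\begin{equation}\label{W}
W=\tfrac12\widehat A(v,s)\nabla v\cdot\nabla v+\tfrac12|\nabla s|^2
+(2R_*+v^1)|\nabla\vartheta|^2 .
\end{equation}
The Euler-Lagrange equations are
\begin{equation}\label{EL}
\begin{gathered}
\dv(\widehat A\nabla v)-\tfrac12D_v\widehat A\,\nabla v\cdot\nabla v
=|\nabla\vartheta|^2\,\mathbf e_1,\\
\Delta s=\tfrac12\pa_s\widehat A\,\nabla v\cdot\nabla v,\qquad
\dv\big((2R_*+v^1)\nabla\vartheta\big)=0 .
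\end{gathered}
\end{equation}
They are invariant under dilations of $X$.

\textbf{Step 2.} We exhibit the two sequences. By \eqref{eqvj} with $j=\infty$, the
maps
\[
u_k(X)=(v_\infty(kX),0,0)
\]
solve \eqref{EL}. Their oscillation on $B_{1/k}$ is a positive constant, and
$\int_{B_1}|\nabla u_k|^2=O(1/k)$ by \eqref{vj}. This is the sequence in (i).

For (ii), let $j=j_k$ and
\[
u_k(X)=\big(v_j(X/\rho_j),\ s_k,\ y\big).
\]
These maps are defined on $\T^4$, since $\rho_jR_j=2\pi/j$ and $1/\rho_j$ is an
integer. They solve \eqref{EL} by \eqref{eqvj} and because $v_j^1$ does not depend
on $y$. The mean of $|\nabla(v_j(X/\rho_j))|^2$ over $\T^4$ is
\[
\rho_j^{-2}R_j^{-3}\int_{T_j}|\nabla v_j|^2dx=(2\pi)^{-3}\int_{T_j}|\nabla v_j|^2dx .
\]
By \eqref{vj}, $u_k$ converges weakly in $H^1$ to $u=(0,0,y)$. For this map the
left side of the first equation in \eqref{EL} is $0$ and the right side is
$\mathbf e_1$. So $u$ is not a critical point.

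\textbf{Step 3.} We return to the setting of the theorem. The components $(v,s)$ of
all these maps lie in a compact subset of $\{|v|<R_*\}\times\R$. We place this set
in a large flat torus of dimension $7$, and extend \eqref{W} from a neighbourhood
of it to a smooth positive definite quadratic density. The target is now a product
$N\subset(\R^2)^8$ of eight round circles.

Near $N$ we use polar coordinates in each factor $\R^2$. There we define the
density as the one just constructed, applied to the eight angles, plus
$\frac12\sum_i|\nabla r_i|^2$, where the $r_i$ are the radii. Away from $N$ we join
it to $\frac12|\nabla u|^2$ by a partition of unity. The radii and the angles are
uncoupled near $N$. Hence a map into $N$ is critical among maps into $N$ exactly
when $\cE u=0$.

If $n>4$, we add $\frac12\sum_{\alpha>4}|\pa_\alpha u|^2$ to the density and let the
maps be independent of the new variables. The conclusions of Step 2 are unchanged.
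\end{proof}

\end{document}
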